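# Uniqueness of the Shrinking Doughnut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension Angenent's doughnut is the only embedded self-shrinking torus of revolution.

## 1. Introduction

A hypersurface of $\mathbb R^{n+1}$ shrinks homothetically under mean curvature flow when its mean curvature is half its support function. Huisken [H] showed that such *self-shrinkers* model singularities of the flow. For every $n\ge2$, Angenent [A] found an embedded self-shrinking $S^1\times S^{n-1}$ of revolution by shooting. Whether there is another has been a standing question (see [KM], [DLN]).

**Theorem** (see 8.1). *For each $n\ge2$ there is exactly one embedded self-shrinking $S^1\times S^{n-1}$ of revolution in $\mathbb R^{n+1}$, up to rotation. Its generating curve is strictly convex and symmetric about the hyperplane through the origin orthogonal to the axis.*

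Kleene and Møller [KM] proved that a complete embedded self-shrinker of revolution is a hyperplane, a round sphere, a round cylinder, or a torus generated by a simple closed curve disjoint from the axis. The theorem completes their classification.

**Previous results.** Drugan and Nguyen [DN] gave a variational construction of such tori; we now know that theirs are Angenent's. Mramor [M] and Ma, Muhammad and Møller [MMM] proved compactness theorems and showed that there are finitely many tori with the additional reflection symmetry. Berchenko-Kogan [BK] computed the spectrum of Angenent's torus in $\mathbb R^3$ numerically. To our knowledge, uniqueness was not known in any dimension. Embeddedness is essential, as Drugan and Kleene [DK] constructed infinitely many immersed examples.

**Our proof.** The main idea comes from the proof of the Double Bubble Conjecture by Hutchings, Morgan, Ritoré and Ros [HMRR]. They rotate a hypersurface of revolution about an axis orthogonal to its own and examine how the zeros of the resulting Jacobi function separate the generating curve. As in Courant's nodal domain theorem, stability limits the number of pieces.

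Our tori are unstable, so we obtain stability one arc at a time from explicit supersolutions. We use the argument twice. First, the rotation function vanishes only once on the outer half of the curve (Lemma 4.3). This orders the principal curvatures there and leads to convexity. Second, the zeros of two stretching fields separate half of the curve into three stable arcs (Proposition 7.1). It follows that Angenent's shooting function has positive derivative at each of its zeros, and so has only one.

**Open questions.** We do not determine the full Morse index of the torus. Nor do we treat tori invariant under a product of two rotation groups.

**Contents.** Sections 2 and 3 collect the equations and variation formulae. Section 4 proves convexity and Section 5 reflection symmetry. Section 6 contains the estimates needed for the separation argument of Section 7. Section 8 concludes the proof.

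## 2. Generating curves

Let $x$ be the coordinate along the axis and $y>0$ the distance to it. Put
$$d=n-1,\quad y_0=\sqrt{2d},\quad q=\frac d{y^2},\quad \beta=\frac y2-\frac dy,\quad b=\frac{d\beta}{dy}=\frac12+q .$$
Parametrize the generating curve by arc length $t$, with normal $(c,s)=(\cos\varphi,\sin\varphi)$. The self-shrinker equation is
$$x'=-s,\qquad y'=c,\qquad \varphi'=k=\tfrac12xc+\beta s. \tag{2.1}$$
Its solutions are the geodesics of the metric $w^2(dx^2+dy^2)$, where $w=y^d\exp(-(x^2+y^2)/4)$. The lines $x=0$ and $y=y_0$ are solutions, and reflection in $x=0$ preserves the equation. A *doughnut* is a simple closed solution $\Gamma$ in $\{y>0\}$. We give it the outer normal and call the enclosed region $\Omega$.

Let $p=xc+ys$. Since $w'/w=xs/2-\beta c$, differentiation gives
$$(ws)'=\tfrac12wx,\qquad (wc)'=-w\beta,\qquad (wk)'=wqsc, \tag{2.2}$$
$$(wp)'=wqxy,\qquad (wyk)'=\tfrac12wcp,\qquad (wxk)'=-w\beta\,sp/y. \tag{2.3}$$

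At a critical point of $x$ we have $x''=-x/2$, and at a critical point of $y$ we have $y''=-\beta$. By uniqueness for (2.1), neither vanishes on a doughnut. So the critical points of $x$ are positive maxima or negative minima, and those of $y$ are maxima above $y_0$ or minima below $y_0$. Likewise, a doughnut crosses $x=0$ transversally.

On a graph $y(x)$, put $V=y\beta=y^2/2-d$ and $K=yk/s$. Then
$$\frac{y_{xx}}{1+y_x^2}=\frac{xy_x}2-\beta,\qquad K=V-\frac{xV_x}2,\qquad V_{xx}=-K+y_x^2(1-K). \tag{2.4}$$

Convexity statements like the next one appear in [A] and [DK].

**Lemma 2.1.** *A solution starting with $x\ge0$, $y<y_0$ and $\varphi=-\pi/2$ has $k>0$ until $\varphi=\pi/2$, and it reaches that value in finite time.*

*Proof.* Initially $k=-\beta>0$. Let $[0,T)$ be the maximal interval on which $k>0$ and $\varphi<0$. There $x$ and $y$ increase. Suppose $\varphi$ does not reach $0$ at a finite time $T$. Then either $k(T)=0$ or the curve goes to infinity. In both cases $wxk$ and $wyk$ tend to $0$ at $T$.

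If $p\ge0$ at some time, then by (2.3) $p$ stays positive afterwards and $wyk$ increases, which is impossible. So $p<0$. Hence $p/s=y-xy_x$ is positive, and it decreases by convexity. Therefore $\theta=sp/y=s^2(p/s)/y$ is positive and strictly decreasing. By (2.2) and (2.3),
$$\int_0^Tw\beta\,\theta\ge0,\qquad \int_0^Tw\beta\le0 .$$
The first inequality forces $\beta$ to change sign, from negative to positive, at some $t_0$. But then $\int w\beta\theta<\theta(t_0)\int w\beta\le0$, a contradiction.

So $\varphi$ reaches $0$, where $k=x/2>0$. While $0<\varphi<\pi/2$, the function $wk$ increases. If this went on forever, we would have $x\to-\infty$, $w\to0$ and $k\to\infty$, although $\varphi$ is bounded. ∎

## 3. Variation formulae

The second variation of weighted length is $Q(u)=-\int wu\,Lu$, where
$$Lu=w^{-1}(wu')'+\left(k^2+qs^2+\tfrac12\right)u$$
(see [CM]). The normal component of a variation through solutions satisfies $Lu=0$.

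From (2.2) we obtain
$$Lx=(k^2+qs^2)x,\qquad Lc=\tfrac12c,\qquad Ls=bs .$$
The product rule then gives
$$L(xs)=qxs-2sck,\qquad L(yc)=qyc-2sck,\qquad Lp=p, \tag{3.1}$$
$$L(xc)=2s^2k,\qquad L(\beta s)=c^2\left[(1+2q)k-2qs/y\right]. \tag{3.2}$$
The functions in (3.2) are the normal components of the stretching fields $x\partial_x$ and $\beta\partial_y$.

The *rotation function*
$$R=xs-yc$$
satisfies $(L-q)R=0$. It comes from rotating the hypersurface about an axis orthogonal to its own. The quotient $R/s$ is the point where the normal line meets the axis, which is the map $f$ of [HMRR, §5].

**Lemma 3.1.** *Let $\mathcal L$ be $L$ or $L-q$, and let $J$ be a compact arc. Let $g$ be continuous, piecewise smooth and positive inside $J$. Suppose that $\mathcal Lg<0$ off a finite set and that $g'$ jumps only downward. Then there is no smooth $u$, positive inside $J$, with $\mathcal Lu\ge0$ and with either $u=0$ or $u'=g'=0$ at each end.*

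*Proof.* The function $w(gu'-ug')$ would be strictly increasing. But it is nonnegative at the first end and nonpositive at the second. ∎

## 4. Convexity

Let $\Gamma$ be a doughnut. The first lemma adapts an argument of Brendle [Br].

**Lemma 4.1.** *$\Gamma$ crosses $x=0$ exactly twice.*

*Proof.* By (2.2), $\oint wx=0$, so there are at least two crossings. Suppose there are more. If every arc of $\Gamma\setminus\{x=0\}$ joined consecutive crossings, $\Gamma$ would be disconnected. So some arc $\gamma$, say in $x>0$, surrounds another.

Let $\Lambda$ be the closure of the component of $\{x>0\}\setminus\Gamma$ just inside $\gamma$. It is compact, with geodesic sides and convex corners. Hence a shortest path in $\Lambda$ joining the ends of $\gamma$ is a geodesic. It cannot run along $x=0$, so $x>0$ in its interior. It is either $\gamma$ or interior to $\Lambda$, and in both cases it can be varied to one side within $\Lambda$. Thus $Q(u)\ge0$ for all $u\ge0$ vanishing at its ends. But $Q(x)=-\int w(k^2+qs^2)x^2<0$. ∎

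It follows that $x$ has just two critical points on $\Gamma$. We call them the *tips*; there $k=|x|/2>0$. They divide $\Gamma$ into a *top* graph $y_+(x)$, on which $s>0$, and a *bottom* graph $y_-(x)$, on which $s<0$.

**Lemma 4.2.** *On the top, $k>0$.*

*Proof.* Suppose $y_+$ has a local minimum, say with $x\ge0$. By Lemma 2.1, with the orientation reversed, $y_+$ rises from there to the right tip. But $y_+$ descends into that tip. So $y_+$ has a single critical point. By (2.2), $wk$ increases as we move from either tip toward it. ∎

**Lemma 4.3.** *The rotation function vanishes exactly once on the top. Consequently $K>1$ there.*

*Proof.* We have $R<0$ at the right tip and $R>0$ at the left tip. The zeros of $R$ are simple, so their number on the top is odd.

At a zero, $xs=yc$. So every zero lies in one of the two arcs $\{x\ge0,\,c\ge0\}$ and $\{x\le0,\,c\le0\}$. Inside each arc, $g=|x|s$ is positive and satisfies $(L-q)g=-2s|c|k<0$ by (3.1). By Lemma 3.1, neither arc contains two zeros. Hence there is exactly one.

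By (2.2) and (2.3),
$$\big(w(yk-s)\big)'=-\tfrac12wsR .$$
So along the top, $w(yk-s)$ first increases and then decreases. It is positive at both tips, hence throughout. ∎

The quantity $w(yk-s)$ is a weighted analogue of the force of a Delaunay curve in [HMRR, §4].

**Proposition 4.4.** *Every doughnut is strictly convex.*

*Proof.* Suppose $y_-$ has a local maximum. It lies above $y_0$ and between two local minima, which lie below $y_0$. Choose $\varepsilon\in(0,d)$ so that $V_-+\varepsilon<0$ at these minima. On the component of $\{V_-+\varepsilon>0\}$ containing the maximum, the ratio $(V_++\varepsilon)/(V_-+\varepsilon)$ attains an interior minimum $\lambda>1$.

At that point $(V_+)_x=\lambda(V_-)_x$. By (2.4), $K_++\varepsilon=\lambda(K_-+\varepsilon)$, so $K_-<K_+$. Also $\mu=\lambda y_-^2/y_+^2>1$, because $\lambda y_-^2-y_+^2=2(\lambda-1)(d-\varepsilon)$. Using (2.4) again, and $K_+>1$,
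$$(V_+-\lambda V_-)_{xx}=-(\lambda-1)\varepsilon+\lambda\,(y_-)_x^2\,\big[\mu(1-K_+)-(1-K_-)\big]<0 .$$
This is impossible at a minimum of the ratio.

So $y_-$ has a single critical point, and $k>0$ on the bottom as in Lemma 4.2. ∎

## 5. Reflection symmetry

Write $\Gamma$ as the union of the graphs $x=f_+(y)$ and $x=-f_-(y)$ over $[y_1,y_2]$, where $y_1<y_0<y_2$. Let $\omega=f_++f_-$ be the width.

**Lemma 5.1.** *$\omega<4$.*

*Proof.* By (2.1) and the divergence theorem, $2\pi=\oint k=\iint_\Omega(1+q)$. Suppose some horizontal chord has length at least $4$. By convexity $|\Omega|\ge2(y_2-y_1)$, so $y_2<y_0+\pi$. Since $y_0\ge\sqrt2$, on $\Gamma$ we have
$$\frac{\beta}{y-y_0}=\frac12\Big(1+\frac{y_0}y\Big)>\lambda:=0.655 .$$

If the chord has height at least $y_0$, let $v=y_+-y_0$ on the projection $I$ of $\overline\Omega\cap\{y\ge y_0\}$ to the axis. Otherwise let $v=y_0-y_-$ on the projection $I$ of $\overline\Omega\cap\{y\le y_0\}$. In both cases $|I|\ge4$. Also $0\in I$, since $xc=2k>0$ where $y=y_0$.

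The function $v$ is concave and positive inside $I$, so (2.4) gives $-v_{xx}\ge\lambda v-xv_x/2$. Thus $v\exp(-x^2/8)$ is a positive supersolution of $-\partial_x^2+x^2/16-1/4-\lambda$. The first Dirichlet eigenvalue of $-\partial_x^2+x^2/16-1/4$ on $I$ is therefore at least $\lambda$.

Now $I$ contains an interval of length $4$ with center $m$, where $|m|\le2$. The test function $\cos(\pi(x-m)/4)$ on that interval has Rayleigh quotient
$$\frac1{16}\Big(\pi^2+m^2+\frac43-\frac8{\pi^2}\Big)-\frac14<0.65 ,$$
a contradiction. ∎

**Proposition 5.2.** *Every doughnut is symmetric about $x=0$.*

*Proof.* Both graphs $x=f_\pm(y)$ solve (2.1), with angles $\varphi_\pm$ increasing from $-\pi/2$ to $\pi/2$. In this proof a dot denotes $d/dy$. Each graph satisfies
$$\dot\varphi=\tfrac12f+\beta\tan\varphi,\qquad \dot f=-\tan\varphi. \tag{5.1}$$
Put $\xi=\operatorname{artanh}s$, so that $\dot\varphi=c\,\dot\xi$. Differentiating (5.1) gives
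$$\ddot\xi=s\dot\xi^2+(\beta\dot\xi+qs)\cosh^2\xi. \tag{5.2}$$

Let $\Delta=\xi_+-\xi_-$. At $y_1$ and at $y_2$, the derivative $\dot s=k$ has the same positive value on both graphs. Hence $\Delta\to0$ at both ends. If $\Delta\equiv0$, then $f_+=f_-$ by (5.1). Otherwise, exchanging the graphs if necessary, $y^{-1}\sinh(\Delta/2)$ has a positive interior maximum. At that point, with $Z=\tanh(\Delta/2)$,
$$\dot\xi_\pm=\rho\pm Z/y\quad\text{for some }\rho,\qquad \ddot\Delta\le0 .$$
We show that in fact $\ddot\Delta>0$.

Write $\varphi_\pm=\sigma\pm\delta$, and put
$$C=c_+c_-,\qquad r=\rho\cos\delta,\qquad M=\frac{Z^2\sin^2\sigma}{1-Z^2}.$$
The addition formulae give
$$Z=\frac{\sin\delta}{\cos\sigma},\qquad C=(1-Z^2)\cos^2\sigma=\frac{\cos^2\sigma\cos^2\delta}{1+M},\qquad \sinh\Delta=\frac{s_+-s_-}C=\frac{2Z}{1-Z^2},$$
$$\sinh(\xi_++\xi_-)=\frac{2\sin\sigma\cos\delta}C,\qquad \cosh(\xi_++\xi_-)=\frac{1+2M}{\cos^2\sigma}+\tan^2\sigma .$$
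Subtracting the two equations (5.2), we find
$$\frac{\ddot\Delta}{\sinh\Delta}=C\Big(\rho^2+\frac{Z^2}{y^2}\Big)+\frac{2r(1-Z^2)\sin\sigma}y+\frac{2\beta r\sin\sigma}C+\Big(\frac\beta y+q\Big)\frac{1+2M}{\cos^2\sigma}+q\tan^2\sigma .$$
Here $\beta/y+q=1/2$. Adding the two equations (5.1) for $\dot\varphi_\pm$ and multiplying by $r/\cos\sigma$ gives
$$\frac{2\beta r\sin\sigma}C=2r^2-\frac{2rZ^2\sin\sigma}y-\frac{r\omega}{2\cos\sigma}.$$
Since $q\ge y^{-2}$, we also have
$$\Big|\frac{2r(1-2Z^2)\sin\sigma}y\Big|\le r^2\cos^2\sigma+q\tan^2\sigma .$$
Combining these, and using $C\rho^2=r^2\cos^2\sigma/(1+M)$,
$$\frac{\ddot\Delta}{\sinh\Delta}\ge\frac{2+M}{1+M}\,r^2-\frac{\omega}{2\cos\sigma}\,r+\frac{1+2M}{2\cos^2\sigma}.$$
The discriminant of this quadratic in $r$ is at most $(\omega^2-16)/(4\cos^2\sigma)$, which is negative by Lemma 5.1. So $\ddot\Delta>0$, a contradiction. ∎

## 6. Estimates on the shape

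The right half of $\Gamma$ consists of a *lower quarter*, from $(0,y_1)$ to the tip $(X,y_*)$, and an *upper quarter*, from the tip to $(0,y_2)$. We distinguish them by superscripts $-$ and $+$. Parametrize each by $\vartheta=\pi/2-|\varphi|\in[0,\pi/2]$, and put
$$c=\sin\vartheta,\qquad S=|s|=\cos\vartheta,\qquad \tau=\tan\vartheta,\qquad B^\pm=\pm\beta .$$
Both quarters then satisfy
$$x_\vartheta=\frac1\kappa,\qquad B_\vartheta=-\frac{b\tau}\kappa,\qquad \kappa=\frac kS=B+\frac{x\tau}2>0,\qquad x(0)=0. \tag{6.1}$$
In terms of $P=xB$ and $G=x\kappa=P+x^2\tau/2$,
$$(x^2)_\vartheta=\frac{2x^2}G,\qquad P_\vartheta=1-\Big(\frac12+b\Big)\frac{x^2\tau}G. \tag{6.2}$$

**Lemma 6.1.** *Let $(x,B)$ and $(\tilde x,\tilde B)$ solve (6.1), with coefficients $\tilde b>b>0$ on $[0,\pi/2)$. Suppose one of $B,\tilde B$ is nonnegative throughout. Then one of the following holds:*

1. *$\tilde B(0)>B(0)$, and $\tilde x<x$ on $(0,\pi/2)$;*
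2. *$\tilde x>x$ and $\tilde P<P$ at $\pi/2$.*

*Proof.* Put $E=\tilde x^2-x^2$, $\Pi=P-\tilde P$, and
$$\Theta=\tilde x^2P-x^2\tilde P=PE+x^2\Pi=\tilde PE+\tilde x^2\Pi .$$
By (6.2),
$$E_\vartheta=\frac{2\Theta}{G\tilde G},\qquad \Pi_\vartheta=\Big(\frac12+b\Big)\frac{\tau\Theta}{G\tilde G}+(\tilde b-b)\frac{\tau\tilde x^2}{\tilde G}. \tag{6.3}$$
With the appropriate expression for $\Theta$, this is a linear system with nonnegative coefficients and positive forcing. So if $E\ge0$ and $\Pi\ge0$ at an interior angle, both increase strictly from then on, and (2) holds.

If $\tilde B(0)\le B(0)$, then (6.1) gives $\tilde B<B$ and $\tilde x>x$ for small $\vartheta>0$. There $\Theta>0$, so $E,\Pi>0$ by (6.3), and (2) holds.

If $\tilde B(0)>B(0)$, then $E<0$ initially. At a first interior zero of $E$ we would have $x^2\Pi=\Theta\ge0$, which gives (2). If there is no such zero, (1) holds. ∎

Put $a=y\kappa=|K|$ on each quarter.

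**Proposition 6.2.** *We have $y_*\ge y_0$, $X\le\sqrt2$, and $x^-<x^+$ on $(0,\pi/2)$. Moreover $a_0=a^-(0)$ satisfies $a_0^2+a_0>d$.*

*Proof.* Apply Lemma 6.1 with the tilde on the lower quarter. We have $b^->b^+$, because $b$ decreases with $y$. The functions $B^\pm$ decrease to opposite values, so one of them is nonnegative. The two quarters end at the same tip, so alternative (1) holds.

At the tip, $E=0$ and $\Theta=2X^3\beta(y_*)$. If this were negative, (6.3) would make $E$ positive just before the tip. Hence $y_*\ge y_0$.

Next, $x=\sqrt2\sin\vartheta$ and $B=\cos\vartheta/\sqrt2$ solve (6.1) with $b=1/2$. Compare this solution with the upper quarter, which now carries the tilde. Alternative (2) would give $\beta(y_*)<0$. So $X\le\sqrt2$ and $B^-(0)>B^+(0)>1/\sqrt2$.

Finally, $a_0=y_1B^-(0)=d-y_1^2/2$. Therefore $a_0^2>y_1^2/2=d-a_0$. ∎

**Lemma 6.3.** *On each quarter, $a$ increases with $\vartheta$.*

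*Proof.* By (2.4), $W=|V_{xx}|$ equals $a+\tau^2(a+1)$ on the lower quarter and $a+\tau^2(a-1)$ on the upper quarter. On the latter, $a>1$ by Lemma 4.3. In both cases
$$2a_x=xW-\int_0^xW\,dx. \tag{6.4}$$
Thus $a_x=O(x^2)$, and $W_x>0$ for small $x>0$. As long as $W$ increases, (6.4) gives $a_x>0$, and this in turn gives $W_x>0$. ∎

In particular $a^-\ge a_0>1/2$. Let $\vartheta_0$ be the angle at which the lower quarter reaches height $y_0$, and let $x_0,c_0,S_0,\tau_0$ be the values there.

**Lemma 6.4.** *If $y_*>y_0$, then $x_0^2\tau_0\ge2\vartheta_0S_0^2$ and $c_0^2>1/2$.*

*Proof.* For $\vartheta\le\vartheta_0$ we have $(\log y)_\vartheta=\tau/a\le2\tau$, so $y\ge y_0S_0^2$. Also $a\le a(\vartheta_0)=y_0x_0\tau_0/2$. Integrating $x_\vartheta=y/a$ gives the first inequality. In particular $x_0^2\ge2S_0^3$.

For $\vartheta\ge\vartheta_0$ we have $P\le0$, so $(x^2)_\vartheta\ge4/\tau$ by (6.2). Hence
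$$2\ge X^2\ge2S_0^3+4\log(1/c_0).$$
If $c_0^2\le1/2$, the right side is at least $2^{-1/2}+2\log2>2$. ∎

By (3.2), $L(\beta s)=2s^2k\,h$, where
$$h^\pm=\tau^2\Big[\frac12+q\Big(1\mp\frac1a\Big)\Big].$$

**Proposition 6.5.** *On each quarter, $h$ increases strictly from $0$ to $\infty$.*

*Proof.* The limits are clear. On the upper quarter, $\tau$, $q$ and $a>1$ all increase with $\vartheta$, which proves the claim there.

On the lower quarter we have $\tau_x=a(1+\tau^2)/y$ and $q_x=-2q\tau/y$. Also $xy\tau=2(a+V)$, so (6.4) becomes
$$y\tau a_x=(a+V)\big(a+\tau^2(1+a)\big)-(V+d)\tau^2 .$$
Using $1/q=2+2V/d$, we obtain
$$\frac{y}{q\tau}\,h_x=A_0+\tau^2A_1,$$
where
$$A_0=4a+1+V\Big(\frac{2a}d-\frac1a\Big),\qquad A_1=4a-1-\frac3a+\frac d{a^2}+V\Big(\frac{2a}d-\frac1a\Big).$$
If $2a^2\ge d$, then since $V>-d$,
$$A_0\ge2a+1+\frac da,\qquad A_1\ge2a-1+\frac{d-3}a+\frac d{a^2}. \tag{6.5}$$

*Case 1: $d\ge2$.* Since $a^2+a>d$, we have $a>1$ and $2a^2>d$. Both bounds in (6.5) are then positive.

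*Case 2: $d=1$ and $a\ge1$.* The second bound in (6.5) equals $(a^2-1)(2a-1)/a^2$, which is nonnegative.

*Case 3: $d=1$ and $a<1$.* Put $\zeta=x/y$. Then
$$a=1-\tfrac12(1-\zeta\tau)y^2,\qquad \zeta_\vartheta=(1-\zeta\tau)/a .$$
So $\zeta\tau<1$ up to the given angle. Write $\bar a\in(1/2,1)$ for the value of $a$ at that angle. At all earlier angles $\zeta_\vartheta\ge1/\bar a-2\zeta\tau$, that is, $(\zeta/S^2)_\vartheta\ge1/(\bar aS^2)$. Integration gives
$$c^2\le a\,\zeta\tau<a,\qquad\text{and hence}\qquad \tau^2<\frac a{1-a}. \tag{6.6}$$

If $2a^2\ge1$, then (6.5) and (6.6) give
$$A_0+\tau^2A_1\ge2a+1+\frac1a-\frac{(1+a)(2a-1)}a=\frac2a>0 .$$

Suppose instead that $2a^2<1$. Then the point lies below $y_0$. For otherwise we could apply (6.6) at $\vartheta_0$, where $\zeta\tau=a$, and obtain $a(\vartheta_0)^2\ge c_0^2>1/2$, contrary to Lemma 6.3. So $V<0$, and the terms containing $V$ are positive. Thus $A_0\ge4a+1$ and $A_1\ge4a-13/4>-4(1-a)$. By (6.6), $A_0+\tau^2A_1>1$. ∎

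## 7. Separation and stability

Parametrize the right half of $\Gamma$ by $t\in[0,\ell]$, from bottom to top. On each quarter put
$$m=\frac{\beta s}{xc}=\frac B{x\tau}.$$
As long as $B>0$, this function decreases strictly from $\infty$ to $0$. By Proposition 6.5, each quarter has a unique point at which $m=h$. Call these points $t^-<t^+$, and let $\gamma^-,\gamma^+>0$ be the common values. For every constant $\gamma$,
$$\gamma xc-\beta s=xc\,(\gamma-m),\qquad L(\gamma xc-\beta s)=2s^2k\,(\gamma-h). \tag{7.1}$$

**Proposition 7.1.** *Each of the arcs $[0,t^-]$, $[t^-,t^+]$ and $[t^+,\ell]$ carries a function $g$ as in Lemma 3.1 for $\mathcal L=L$. On the two outer arcs, $g'=0$ at $t=0$ and $t=\ell$ respectively.*

*Proof.* On the outer arcs, take $g=\beta s-\gamma^\pm xc$ and use (7.1).

For the middle arc, suppose first that $y_*>y_0$. We claim that
$$\gamma^+\le\tau_0^2<h^-(\vartheta_0). \tag{7.2}$$
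The second inequality holds because $q=1/2$ at height $y_0$.

For the first, $h^+$ increases and $m^+$ decreases, so $\gamma^+\le\max\{h^+(\vartheta_0),m^+(\vartheta_0)\}$. On the upper quarter $q\le1/2$, so $h^+(\vartheta_0)\le\tau_0^2$. By (6.2), $P^+\le\vartheta$. Proposition 6.2 and Lemma 6.4 then give
$$m^+(\vartheta_0)=\frac{P^+}{(x^+)^2\tau_0}\le\frac{\vartheta_0}{x_0^2\tau_0}\le\frac1{2S_0^2}\le\tau_0^2 .$$
This proves (7.2).

Now put $g=xc-\beta s/\gamma$, where
$$\gamma=\begin{cases}\gamma^-&\text{from }t^-\text{ to height }y_0,\\ \max\{\gamma^-,\gamma^+\}&\text{from height }y_0\text{ to the tip},\\ \gamma^+&\text{from the tip to }t^+.\end{cases}$$
Since $\beta s$ vanishes at both junctions, $g$ is continuous. It is positive inside the arc. By (7.1), (7.2) and Proposition 6.5, $Lg<0$ inside each piece.

At the first junction, $-\beta s$ is increasing and $1/\gamma$ does not increase. At the second, $-\beta s$ is decreasing and $1/\gamma$ does not decrease. So $g'$ jumps only downward.

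If $y_*=y_0$, the middle piece is absent. Then $\beta s$ has a double zero at the tip, and the same $g$ is $C^1$. ∎

**Corollary 7.2.** *If $L\psi=0$, $\psi(0)=1$ and $\psi'(0)=0$, then $\psi'(\ell)>0$.*

*Proof.* Let $\mu_0<\mu_1<\mu_2<\cdots$ be the Neumann eigenvalues of $-L$ on $[0,\ell]$. The $j$th eigenfunction has exactly $j$ zeros.

The function $p$ satisfies $Lp=p$ and the Neumann conditions. By (2.3), $wp$ increases, from a negative to a positive value. Hence $\mu_1=-1$.

The two zeros of the next eigenfunction separate $[0,\ell]$ into three nodal arcs. At least one of these lies within the corresponding arc of Proposition 7.1. By Lemma 3.1, $\mu_2>0$.

Now let $u$ solve $Lu+\mu u=0$ with $u(0)=1$ and $u'(0)=0$. Write $u=\varrho\cos\theta$ and $wu'=-\varrho\sin\theta$, with $\theta(0)=0$. By Sturm's theory, $\theta(\ell)$ increases with $\mu$ and equals $j\pi$ at $\mu_j$. At $\mu=0$ it therefore lies in $(\pi,2\pi)$, and so $\psi'(\ell)>0$. ∎

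## 8. Proof of the uniqueness theorem

**Theorem 8.1.** *For each $n\ge2$ there is exactly one doughnut. It is strictly convex and symmetric about $x=0$.*

*Proof.* Angenent [A] proved that a doughnut exists. Convexity and symmetry are Propositions 4.4 and 5.2.

For $\eta\in(0,y_0)$, consider the solution starting at $(0,\eta)$ with $\varphi=-\pi/2$. By Lemma 2.1 it first reaches $\varphi=\pi/2$ at a time $\ell(\eta)$, with $k>0$ up to and including that time. Hence $F(\eta)=x(\ell(\eta))$ is a smooth function on $(0,y_0)$.

Every doughnut gives a zero of $F$ and is determined by it. Conversely, if $F(\eta)=0$, the arc and its reflection form a doughnut.

At such a zero, the derivative of the family with respect to $\eta$ has normal component $-\psi$, with $\psi$ as in Corollary 7.2. If its tangential component at the moving endpoint is $v$, the angle there changes at the rate $\psi'(\ell)+k(\ell)v$. This rate is zero, and the unit tangent at the endpoint is $(-1,0)$. Therefore
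$$F'(\eta)=-v=\frac{\psi'(\ell)}{k(\ell)}>0 .$$
A smooth function on an interval whose derivative is positive at every zero has at most one zero. ∎

## References

[A] S. B. Angenent, Shrinking doughnuts, in *Nonlinear Diffusion Equations and Their Equilibrium States, 3*, Birkhäuser, 1992, 21–38.

[BK] Y. Berchenko-Kogan, Numerically computing the index of mean curvature flow self-shrinkers, *Results Math.* **77** (2022).

[Br] S. Brendle, Embedded self-similar shrinkers of genus 0, *Ann. of Math.* **183** (2016), 715–728.

[CM] T. H. Colding and W. P. Minicozzi II, Generic mean curvature flow I: generic singularities, *Ann. of Math.* **175** (2012), 755–833.

[DK] G. Drugan and S. J. Kleene, Immersed self-shrinkers, *Trans. Amer. Math. Soc.* **369** (2017), 7213–7250.

[DLN] G. Drugan, H. Lee, and X. H. Nguyen, A survey of closed self-shrinkers with symmetry, *Results Math.* **73** (2018).

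[DN] G. Drugan and X. H. Nguyen, Shrinking doughnuts via variational methods, *J. Geom. Anal.* **28** (2018), 3725–3746.

[H] G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, *J. Differential Geom.* **31** (1990), 285–299.

[HMRR] M. Hutchings, F. Morgan, M. Ritoré, and A. Ros, Proof of the double bubble conjecture, *Ann. of Math.* **155** (2002), 459–489.

[KM] S. J. Kleene and N. M. Møller, Self-shrinkers with a rotational symmetry, *Trans. Amer. Math. Soc.* **366** (2014), 3943–3963.

[MMM] J. M. S. Ma, A. Muhammad, and N. M. Møller, Entropy bounds, compactness and finiteness theorems for embedded self-shrinkers with rotational symmetry, *J. Reine Angew. Math.* **793** (2022), 239–259.

[M] A. Mramor, Compactness and finiteness theorems for rotationally symmetric self shrinkers, *J. Geom. Anal.* **31** (2021), 5094–5107.
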